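\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\dC}{\mathbb C}
\newcommand{\dF}{\mathbb F}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dR}{\mathbb R}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fS}{\mathfrak S}
\newcommand{\rH}{\mathrm H}
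\newcommand{\sC}{\mathscr C}
\newcommand{\sS}{\mathscr S}
\newcommand{\tT}{\mathtt T}
\newcommand{\tc}{\mathtt c}
\newcommand{\CF}{\mathbf 1}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UG}{U}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ver}{Ver}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Abelian fundamental group of unitary Shimura varieties]
{Complex multiplication for the abelian fundamental group of unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this article, we prove an analogue with torsion coefficients of Liu's theorem on the Albanese variety of unitary Shimura varieties of signature $(n-1,1)$. For every $n\geq 3$ and every $N$, the Galois group acts on the first cohomology of the tower with coefficients in $\dZ/N$ through an abelian quotient, and it obeys the reciprocity law of conjugate symplectic characters. Moreover, every class generates a quotient of an integral Weil representation at each good split place. The proof is geometric: we show that classes are detected by the Fermat curves in the supersingular locus.
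\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Albanese variety and torsion classes}

We begin with what is known in characteristic zero. Let $E/F$ be a CM extension with involution $\tc$ and quadratic character $\mu_{E/F}$, and fix an embedding $E\subseteq\dC$ above a real place $\tau$ of $F$. Let $V$ be a hermitian space over $E$ of rank $n\geq 3$, of signature $(n-1,1)$ at $\tau$ and $(n,0)$ at the other real places. Put $G\coloneqq\UG(V)$. For a neat open compact subgroup $K\subseteq G(\bA_F^\infty)$, we have the Shimura variety $\Sh_K$ over $E$, its toroidal compactification $X_K$, and the Albanese variety $A_K$ of $X_K$. We write $\Sh_\infty$ and $A_\infty$ for the limits over $K$.

Liu \cite[Theorem~1.1, Proposition~4.13, Theorem~4.15]{Liu21} proved that
\begin{align}\label{eq:liu}
\rH^1(A_\infty,\dC)\simeq\bigoplus_{\mu,\varepsilon,\chi}\omega(\mu,\varepsilon,\chi),\qquad
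A_K\sim\prod_\mu A_\mu^{d(\mu,K)}.
\end{align}
In the sum, $\mu$ runs over conjugate symplectic automorphic characters of $\bA_E^\times$ of weight one, $\varepsilon$ runs over a nonempty set of local signs depending on $\mu$, and $\chi$ runs over all characters of the profinite group
\[
T\coloneqq E^1\backslash(\bA_E^\infty)^1 .
\]
The Weil representation $\omega(\mu,\varepsilon,\chi)$ is nonzero with central character $\chi$. In \'etale cohomology, $\Gal(E^\ac/E)$ acts on it through $\mu^\alg\coloneqq\mu|\;|_E^{-1/2}$, which is the CM character of the abelian variety $A_\mu$. In Galois terms, the condition that $\mu$ be conjugate symplectic reads
\[
\mu^\alg\circ\Ver=\kappa,\qquad
\kappa\coloneqq\mu_{E/F}\cdot\chi_{\mathrm{cyc}}^{-1}\colon\Gal(E^\ac/F)\to\widehat\dZ^\times,
\]
where $\Ver\colon\Gal(E^\ac/F)\to\Gal(E^\ac/E)^\ab$ is the transfer.

The decomposition \eqref{eq:liu} describes the abelianized fundamental group after tensoring with $\dQ$. It says nothing about the torsion subgroup, that is, about the abelian \'etale covers of $X_K$ that are not induced from $A_K$. Our goal is to treat all abelian covers. Fix an arbitrary integer $N\geq 1$, and put
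\[
\Lambda\coloneqq\dZ/N,\qquad \bH\coloneqq\rH^1(\Sh_\infty,\Lambda)=\varinjlim_K\rH^1(\Sh_K,\Lambda).
\]
Note that $\rH^1(\Sh_K,\Lambda)$ contains $\rH^1(X_K,\Lambda)$. We call a rational prime $\ell$ \emph{good for $K$} if $\ell\nmid 2N\operatorname{disc}(E)$ and $K=K_\ell\times K^\ell$, where $K_\ell$ is the stabilizer of a self-dual lattice $L_\ell\subseteq V\otimes\dQ_\ell$. Almost all primes are good for a given $K$.

\begin{theorem}[Subsections \ref{ss:reciprocity} and \ref{ss:weil}]\label{th:main}
Let $n\geq 3$ and $N\geq 1$ be arbitrary.
\begin{enumerate}
\item The group $\Gal(E^\ac/E)$ acts on $\bH$ through its abelianization. For every $\sigma\in\Gal(E^\ac/F)$, the element $\Ver(\sigma)$ acts by the scalar $\kappa(\sigma)$.

\item Let $c\in\bH$ come from level $K$. Let $v$ be a place of $F$ split in $E$ whose residue characteristic is good for $K$. Choose a place $w$ of $E$ above $v$, which identifies $G(F_v)$ with $\GL(V_w)$, and a geometric Frobenius element $\Fr_w$. Then there is a unique homomorphism
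\[
\theta_c\colon\sS(V_w,\dZ)^{O_{E_w}^\times}\to\bH
\]
such that $\theta_c(\CF_{L_w})=c$ and
\[
g\,\theta_c(\phi)=\Fr_w^{\val(\det g)}\theta_c\bigl(\phi(g^{-1}\,\cdot\,)\bigr)\qquad\text{for all }g\in\GL(V_w)\text{ and all }\phi.
\]
\end{enumerate}
\end{theorem}

In (2), the source is the group of integer valued Schwartz functions invariant under scaling by units. If $\Fr_w$ acts through $\mu^\alg$, then the displayed formula is the usual one for the Weil representation attached to $\mu$.

The theorem makes no assumption on the primes dividing $N$ or on the level at those primes. It involves no localization at a maximal ideal of a Hecke algebra, and it covers both proper and nonproper Shimura varieties. Letting $N$ vary in (1), we also get a proof without automorphic forms that the Tate module of $A_K$ is an abelian Galois representation.

Combined with \eqref{eq:liu}, the theorem shows that torsion classes form no Galois--Hecke modules other than those obtained from the Albanese varieties.

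\begin{corollary}[Subsection \ref{ss:corollaries}]\label{co:subquotient}
For every $K$, there exist $K'\subseteq K$ and $m\geq 1$ such that the image of $\rH^1(\Sh_K,\Lambda)$ in $\bH$ is a subquotient of $\rH^1(A_{K'},\widehat\dZ)^{\oplus m}$. This is compatible with the actions of $\Gal(E^\ac/E)$, of the center of $G(\bA_F^\infty)$, and of the spherical Hecke algebras at all split places whose residue characteristic is good for $K$ and $K'$.
\end{corollary}

At a finite level, we also have the group of \emph{congruence classes}
\[
B_K\coloneqq\ker\bigl(\rH^1(\Sh_K,\Lambda)\to\bH\bigr).
\]
The image of $\Ver$ acts trivially on it, so the passage to the limit is necessary for the second assertion of Theorem \ref{th:main}(1). Away from an explicit set of primes that is independent of $K$, the congruence classes split off.

\begin{corollary}[Subsection \ref{ss:corollaries}]\label{co:finite}
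Suppose that $N$ is prime to $2\operatorname{disc}(E)$. Then for every $K$, there is an isomorphism of Galois modules
\[
\rH^1(\Sh_K,\Lambda)\simeq B_K\oplus\bH^K,
\]
and $\Gal(E^\ac/E)$ acts on $\rH^1(\Sh_K,\Lambda)$, hence on $\rH^1(X_K,\Lambda)$, through an abelian quotient.
\end{corollary}

\begin{remark}
The strongest integral form of \eqref{eq:liu} would be the surjectivity of $\rH^1(A_\infty,\Lambda)\to\bH$, which says that every abelian cover is induced from the Albanese variety at a deeper level. We have not been able to prove or disprove this. Our results determine the type of the modules that occur, but not their multiplicities.
\end{remark}

\subsection{An approach through the supersingular locus}

Let $\fp$ be an inert prime of $F$ of degree one, above a good prime $p$. The reduction of $\Sh_K$ at $\fp$ contains a configuration of Fermat curves of degree $p+1$. On the first cohomology of each of them, the Frobenius acts by the scalar $-p$. Thus, Theorem \ref{th:main}(1) follows from the Chebotarev density theorem once we know that restriction to these curves is injective in the tower.

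This injectivity is Theorem \ref{th:injective}, and we prove it in three steps.
\begin{itemize}
\item A class that vanishes on the Fermat curves at one prime $\fp$ is fixed by $G(F_\fp)$.
\item By strong approximation, such a class vanishes on the Fermat curves at almost every inert prime of degree one.
\item The class then extends to a character of an $S$-arithmetic group with $S$ infinite, and such a character is trivial on a congruence subgroup.
\end{itemize}
For Theorem \ref{th:main}(2), we find a Fermat curve in the bad reduction of a Shimura curve inside $\Sh_K$. This allows us to transport the congruence relation from the curve to $\Sh_K$.

\subsection{Relation with earlier work}

That the Albanese variety is of CM type goes back to Murty and Ramakrishnan \cite{MR92}, building on the theory of automorphic forms on $\UG(3)$; see also \cite{GR91}. Restriction to smaller Shimura varieties is the method of \cite{MR92} and \cite{Liu21}, and Proposition \ref{pr:curve} is a torsion version of it. For higher degrees in characteristic zero, see \cite{BMM16,Sto25}. With torsion coefficients, the theorems of Emerton--Gee \cite{EG15}, Caraiani--Scholze \cite{CS17} and Boyer \cite{Boy19} give vanishing outside the middle degree at suitably generic maximal ideals. Theorem \ref{th:main} describes, in degree one, the classes that remain.

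Several ideas in the proof are borrowed. The geometry of the supersingular locus is due to Vollaard and Wedhorn \cite{Vol10,VW11}, and the Hasse invariants on strata are due to Boxer \cite{Box15} and Goldring--Koskivirta \cite{GK19}. The principle that a cover which splits along the supersingular locus comes from an $S$-arithmetic group is Ihara's, for curves \cite{Iha75}. The argument with tori in Subsection \ref{ss:characters} is adapted from Prasad and Rapinchuk \cite{PR16}.

\subsection{Structure of the article}

Section \ref{ss:2} is devoted to the geometry at an inert prime. Section \ref{ss:3} establishes the injectivity of restriction to Fermat curves. Section \ref{ss:4} deduces Theorem \ref{th:main} and its corollaries.

\subsection{Notation and conventions}\label{ss:notation}

\begin{itemize}
\item The cohomology of a variety over $E$ means that of its base change to $E^\ac$. A \emph{torsor} is an \'etale $\Lambda$-torsor. Uniformizers correspond to geometric Frobenius elements.

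\item Put $H\coloneqq\SU(V)$. Since $n\geq 3$, it is isotropic at every finite place $v$. Hence $H(F_v)$ is perfect and has no proper noncentral normal subgroup \cite[\S7.2]{PlR94}.

\item The determinant identifies the set of geometric components of $\Sh_\infty$ with $T$. The Galois group acts on this set through the map $\Gal(E^\ac/E)^\ab\to T$ given by $a\mapsto a/a^\tc$ on id\`eles \cite[Remark~C.2]{Liu21}. This map is surjective, and its kernel is the image of $\Ver$.

\item By the Hochschild--Serre spectral sequence, $B_K=\rH^1(K,\sC^\infty(T,\Lambda))$, and we have an exact sequence of Galois modules
\begin{align}\label{eq:hs}
0\to B_K\to\rH^1(\Sh_K,\Lambda)\to\bH^K\to\rH^2(K,\sC^\infty(T,\Lambda)).
\end{align}
By Shapiro's lemma, $B_K$ is a sum of copies of $\Hom_{\mathrm{cont}}(K\cap H(\bA_F^\infty),\Lambda)$.
\end{itemize}

\section{The supersingular locus}\label{ss:2}

In this section, we study torsors near the supersingular locus. Subsection \ref{ss:models} lists the known facts that we use. Subsections \ref{ss:torsors} and \ref{ss:tubes} treat torsors on the Rapoport--Zink space and on the supersingular tube. Subsection \ref{ss:frobenius} computes the Frobenius on Fermat curves.

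Throughout, $p$ is good for $K$, and $\fp$ is a prime of $F$ above $p$, inert in $E$, with $F_\fp=\dQ_p$. We fix a place of $E^\ac$ above $\fp$. Put $k\coloneqq\dF_p^\ac$ and $W\coloneqq W(k)$, and let $\bC$ be a completed algebraic closure of $W[1/p]$.

\subsection{Integral models and uniformization}\label{ss:models}

\subsubsection*{(F1) Models}
By \cite[\S\S C.3--C.4]{Liu21} (see also \cite{RSZ20}), $\Sh_K$ has a smooth canonical model $\cS_K$ over $O_{E_\fp}$, compatibly with the action of $G(\bA_F^{\infty,p})$. Its base change $\cS_{K,W}$ parameterizes polarized abelian schemes $A$ with an $O_E$-action and a level structure relative to a fixed CM abelian scheme $A_0$ over $W$. On the generic fiber, $\Hom_{O_E}(\mathrm T_\fp A_0,\mathrm T_\fp A)$ is the local system defined by the $K_\fp$-module $L_\fp$.

There is a finite \'etale map from $\cS_{K,W}$ to a PEL moduli scheme $\cM$ over $W$ with good reduction. The scheme $\cS_{K,W}$ is proper or has a smooth toroidal compactification \cite{Lan13}. As $p\nmid N$, we therefore have
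\[
\rH^1(\Sh_K,\Lambda)=\rH^1(\cS_{K,W},\Lambda)=\rH^1(\cS_{K,k},\Lambda),
\]
compatibly with the action of the decomposition group.

\subsubsection*{(F2) Uniformization}
Let $\cN$ be the unitary Rapoport--Zink space of signature $(n-1,1)$ and height zero over $W$. Let $\bar V$ be the totally positive definite hermitian space that is isomorphic to $V$ at all finite places except $\fp$. Put $\bar G\coloneqq\UG(\bar V)$ and $\bar H\coloneqq\SU(\bar V)$. The completion of $\cS_{K,W}$ along the locus where $A[\fp^\infty]$ is supersingular is
\begin{align}\label{eq:uniformization}
\bar G(F)\backslash\bigl(\cN\times\bar G(\bA_F^{\infty,\fp})/K^\fp\bigr),
\end{align}
equivariantly for $G(\bA_F^{\infty,p})$ \cite[\S C.4]{Liu21}.

We call the rigid generic fiber of \eqref{eq:uniformization} over $\bC$, or its preimage in a finite \'etale cover, the \emph{tube}. At a level $K'_\fp K^\fp$ with $K'_\fp\subseteq K_\fp$, the tube is given by the same formula, with $\cN$ replaced by the member of level $K'_\fp$ of the Rapoport--Zink tower. The group $G(F_\fp)$ acts on these tubes through its action on that tower \cite[Theorem~6.36]{RZ96}.

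\subsubsection*{(F3) The reduced scheme of $\cN$}
The following is proved in \cite{Vol10,VW11}. The scheme $\cN_{\mathrm{red}}$ is connected. It is a locally finite union of smooth connected projective varieties $\cN_M$, indexed by vertex lattices $M$. A nonempty intersection of two of them is a third, and the flag complex of this partially ordered set is the Bruhat--Tits building of $\bar H(F_\fp)$.

If $\cN_M$ has dimension $a$, then up to a universal homeomorphism, it is the variety
\[
Y_a\coloneqq\{U\subseteq k^{2a+1}\mid \dim U=a,\ \beta(U,U)=0\},\qquad \beta(x,y)\coloneqq\sum_i x_iy_i^p .
\]
Call a subspace of $k^{2a+1}$ \emph{rational} if it is defined over $\dF_{p^2}$. The varieties $\cN_{M'}$ inside $\cN_M$ correspond to $Y_Z\coloneqq\{U\in Y_a\mid Z\subseteq U\}$, where $Z$ is rational and totally isotropic.

The group $\bar H(F_\fp)$ is transitive on the $\cN_M$ of a given dimension. Those of dimension zero are the \emph{superspecial points}. Those of dimension one are the \emph{Fermat curves}. Each of the latter is isomorphic to the plane curve $y^p+y=x^{p+1}$ of genus $p(p-1)/2$ and contains $p^3+1$ superspecial points. Its stabilizer in $\bar H(F_\fp)$ acts on it through a group containing $\SU_3(\dF_p)$.

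\subsubsection*{(F4) Ekedahl--Oort strata}
The special fiber $\cM_k$ has exactly one Ekedahl--Oort stratum of each dimension $0,\dots,n-1$. These are determined by $A[\fp]$ and are linearly ordered by closure \cite{BW06,ViW13}. The supersingular locus is the union of the strata of dimension at most $h\coloneqq\lfloor(n-1)/2\rfloor$. The union of the strata of dimension at most one is the image of the Fermat curves \cite{VW11}.

Let $\cM^*$ be the minimal compactification of $\cM$, with its ample Hodge line bundle $\omega$. The boundary of $\cM^*_k$ is a finite set. On the closure in $\cM^*_k$ of each stratum, a positive power of $\omega$ has a section whose nonvanishing locus in $\cM_k$ is that stratum \cite{Box15}.

\subsection{Torsors on the Rapoport--Zink space}\label{ss:torsors}

\begin{lem}\label{le:rz}
A torsor on $\cN$ that is trivial on every Fermat curve is trivial.
\end{lem}

\begin{proof}
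We first show that the torsor is trivial on each $\cN_M$, by induction on $a=\dim\cN_M$. We may assume $a\geq 2$ and work on $Y_a$. Fix a rational point $P\in Y_a$. Then $P^\perp$ has dimension $a+1$, and every isotropic vector in $P^\perp$ lies in $P$. Consider
\[
D\coloneqq\{U\in Y_a\mid U\cap P^\perp\neq 0\},
\]
which is a hyperplane section for the Pl\"ucker embedding.

Take $U\in D$ and put $Z\coloneqq U\cap P^\perp=U\cap P$. Let $\varphi$ be the $p^2$-th power map on coordinates, so that $\beta(\varphi x,y)=\beta(y,x)^p$. Then $\beta(Z+\varphi Z,U+P^\perp)=0$. Since $U+P^\perp$ has codimension $\dim Z$, we get $\varphi Z=Z$. It follows that $D$ is the union of the $Y_x$ for rational lines $x\subseteq P$.

By induction, the torsor is trivial on each $Y_x$. Choose a point in its fiber over $P$, and take the section over each $Y_x$ through this point. The intersections $Y_x\cap Y_{x'}=Y_{x+x'}$ are connected and contain $P$, so these sections glue to a section over $D$. As $D$ is ample and $a\geq 2$, its preimage in any connected finite \'etale cover of $Y_a$ is connected. Thus, the torsor is trivial on $Y_a$.

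The sets of sections over the various $\cN_M$ now form a local system on the building. The building is simply connected, so there is a compatible family of sections. It glues to a section over $\cN_{\mathrm{red}}$, which lifts to $\cN$.
\end{proof}

\subsection{Connectedness of tubes}\label{ss:tubes}

\begin{lem}\label{le:tube}
Let $Y$ be a nonempty connected scheme, finite \'etale over $\Sh_{K,\bC}$. Then the tube of $Y$ is nonempty and connected. Consequently, for two torsors on any finite \'etale cover of $\Sh_{K,\bC}$, every isomorphism between them over the tube extends uniquely.
\end{lem}

\begin{proof}
Take the sections in (F4) for the strata of dimensions $n-1,\dots,h+1$. By ampleness, suitable powers of them lift to sections $s_{n-1},\dots,s_{h+1}$ of powers of $\omega$ on $\cM^*$. Their common zero set in $\cM_k^*$ agrees with the supersingular locus away from the boundary. This zero set has no isolated points because $h\geq 1$, and the supersingular locus is proper. Hence the two sets coincide.

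Descend $Y$ to a finite extension of $W[1/p]$, with ring of integers $O$ and uniformizer $\varpi$. Let $\cY$ be the normalization of $\cM^*_O$ in $Y$, and let $Z\subseteq\cY$ be the preimage of the supersingular locus. The completion of $\bigoplus_{j\geq 0}\rH^0(\cY,\omega^j)$ at its graded maximal ideal is a complete normal local domain of dimension $n+1$. In its spectrum, the cone over $Z$ is cut out by the $n-h$ elements $\varpi,s_{n-1},\dots,s_{h+1}$.

We now apply Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}: the quotient of a complete local domain of dimension $\delta$ by at most $\delta-2$ nonunits has nonempty and connected punctured spectrum. Since $n-h\leq n-1$, the set $Z$ is nonempty and connected.

The completion of $\cY$ along $Z$ is normal, so its generic fiber is connected by \cite[Theorem~7.4.1]{dJ95}. This holds for every finite extension of $O$, which proves the first assertion. For the second, apply the first to each component of the scheme of isomorphisms between the two torsors.
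\end{proof}

\subsection{Frobenius on Fermat curves}\label{ss:frobenius}

Fix a Fermat curve $C\subseteq\cN$. For $g\in\bar G(\bA_F^\infty)$, the uniformization gives a morphism
\[
\iota_g\colon C\to\cS_{K,k},\qquad z\mapsto[g_\fp z,g^\fp].
\]
A vector $e\in V$ that is negative at $\tau$ defines a point of the complex ball, which we also denote by $e$.

\begin{lem}\label{le:cm}
Let $e\in V$ be negative at $\tau$, and suppose that $e$ belongs to $L_\fp$ and has unit norm at $\fp$. Then for every $g\in G(\bA_F^{\infty,p})$, the point $[e,g]$ of $\Sh_K$ belongs to $\cS_K(O_{E_\fp})$ and has superspecial reduction.
\end{lem}

\begin{proof}
This is a special point for the torus $\UG(Ee)$, with reflex field $E$. The reciprocity map sends $E_\fp^\times$ into $\UG(Ee)(F_\fp)$, which is contained in $K_\fp$. Hence the point is defined over $E_\fp$. The corresponding abelian variety is of CM type, so the point is integral.

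Complete $e$ to an orthogonal basis of $L_\fp$. This decomposes $A[\fp^\infty]$ into a product of $n$ groups of dimension one and height two, each with an action of $O_{E_\fp}$. The reduction of such a product is superspecial.
\end{proof}

\begin{proposition}\label{pr:frobenius}
Let $\Fr_\fp\in\Gal(E^\ac/E)$ be a geometric Frobenius element at the chosen place. For all $c\in\rH^1(\Sh_K,\Lambda)$ and $g\in\bar G(\bA_F^\infty)$, we have $\iota_g^*(\Fr_\fp c)=-p\cdot\iota_g^*c$.
\end{proposition}

\begin{proof}
We are free to shrink $K^p$. So we may assume that each $\iota_g$ is a closed immersion, and that two distinct images meet in at most one point.

By weak approximation for $\bar G$ at the places above $p$, the group $G(\bA_F^{\infty,p})$ is transitive on the superspecial points of $\varprojlim_{K^p}\cS_{K,k}$. A vector $e$ as in Lemma \ref{le:cm} exists by weak approximation in $V$. Thus, all superspecial points of $\cS_{K,k}$ are defined over $\dF_{p^2}$.

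Next we check that the Frobenius preserves the strata. The Tate module $\mathrm T_\fp A_0$ is the restriction to inertia of a Lubin--Tate character of $E_\fp$. By (F1), the local system $\mathrm T_\fp A$ therefore descends to $\Sh_K\otimes_EE_\fp$. As $\cS_{K,W}$ is normal, Tate's full faithfulness theorem shows that $A[\fp^\infty]$ is isomorphic to its pullback by the Frobenius of $W$ over $O_{E_\fp}$. The isomorphism respects the $O_E$-action and, up to a unit, the polarization. So the strata are preserved, and by (F4) the Frobenius permutes the curves $\iota_g(C)$.

Each of these curves contains $p^3+1$ rational points, hence is mapped to itself. It thus descends to a curve over $\dF_{p^2}$ of genus $p(p-1)/2$ with at least
\[
p^3+1=p^2+1+p(p-1)\cdot p
\]
rational points. This is the Weil bound, so all Frobenius eigenvalues are equal to $-p$. By semisimplicity, the Frobenius endomorphism of the Jacobian is multiplication by $-p$. The proposition follows.
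\end{proof}

\section{Restriction to Fermat curves}\label{ss:3}

In this section, we show that the curves $\iota_g(C)$ detect all classes in the tower. Subsection \ref{ss:characters} contains the group theory, and Subsection \ref{ss:injective} combines it with the results of Section \ref{ss:2}.

\subsection{Characters of $S$-arithmetic groups}\label{ss:characters}

Let $S$ be a set consisting of all but finitely many of the primes of $F$ that are inert in $E$ and have degree one. We follow the method of \cite{PR16}, giving the details for this set $S$.

Let $R\subseteq H$ be a maximal $F$-torus. Its cocharacter group is $\{a\in\dZ^n\mid\sum a_i=0\}$. The Galois group of $F$ acts on it through $\fS_n\times\{\pm1\}$, the second component being $\mu_{E/F}$. We say that $R$ is \emph{generic} if the image is the whole of this group. Put $\nu\coloneqq 2\cdot n!$.

\begin{lem}\label{le:torus}
If $R$ is generic, then the closure of $R(F)$ in $R(\bA_F^{\infty,S})$ contains all $\nu$-th powers.
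\end{lem}

\begin{proof}
Let $\psi$ be a unitary character of $R(\bA_F^{\infty,S})$ that is trivial on $R(F)$. We must show that $\psi^\nu=1$. Since $R$ is anisotropic, $\psi$ has finite order. Regard it as a character of $R(F)\backslash R(\bA_F)$ that is trivial at $S$ and at infinity. Let $P$ be the splitting field of $R$. For a cocharacter $\lambda$, define a Hecke character of $P$ by
\[
\psi_\lambda\coloneqq\psi\circ\Nm_{P/F}\circ\lambda .
\]
We have $\psi_{s\lambda}=\psi_\lambda\circ s^{-1}$ for $s\in\Gal(P/F)$.

Take $s=((ij),-1)$, with fixed field $P_0$, so that $P=P_0E$. Almost every degree one prime of $P_0$ that is inert in $P$ lies above $S$. The restriction of $\psi_\lambda$ to the id\`eles of $P_0$ is trivial at such a prime. By the Chebotarev density theorem, the associated character of $\Gal(E^\ac/P_0)$ is trivial on the complement of the index two subgroup $\Gal(E^\ac/P)$. Hence it is trivial, and
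\[
\psi_{\lambda+s\lambda}=\psi_\lambda\circ\Nm_{P/P_0}=1 .
\]
For $\lambda=e_i-e_m$ with $m\notin\{i,j\}$, we have $\lambda+s\lambda=e_i-e_j$. These vectors generate the cocharacter group. Therefore $\psi$ is trivial on $\Nm_{P/F}R(\bA_P)$, which contains all $\nu$-th powers because $[P:F]=\nu$.
\end{proof}

\begin{proposition}\label{pr:character}
Let $K^S\subseteq H(\bA_F^{\infty,S})$ be an open compact subgroup, and put $\Gamma_S\coloneqq H(F)\cap K^S$. Every homomorphism $f\colon\Gamma_S\to\Lambda$ vanishes on $H(F)\cap K'$ for some open compact subgroup $K'\subseteq H(\bA_F^\infty)$.
\end{proposition}

\begin{proof}
Let $\widehat H_S$ be the completion of $H(F)$ for the topology defined by the subgroups of finite index in $\Gamma_S$. By strong approximation, there is an open surjection $\pi\colon\widehat H_S\to H(\bA_F^{\infty,S})$ with profinite kernel $C_S$. Conjugation gives a smooth action of $H(\bA_F^{\infty,S})$ on $\Hom_{\mathrm{cont}}(C_S,\Lambda)$. We claim that this action is trivial.

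Fix a finite place $v\notin S$, a maximal $F_v$-torus $R_v$ of $H$, an element $a\in R_v(F_v)$, and an element $x\in C_S$. For each conjugacy class of $\fS_n$, fix a split place $u\neq v$ and an unramified maximal torus of $\SL_n$ over $F_u$ of that type, using distinct places for distinct classes.

Let $U$ be an open compact subgroup of $\widehat H_S$. The set $\pi(xU)=\pi(U)$ is a neighborhood of $1$, and $H(F)$ is dense in $\widehat H_S$. So there is a regular semisimple element $t_U\in H(F)\cap xU$ that satisfies the following open conditions:
\begin{itemize}
\item at each auxiliary place $u$, its centralizer is conjugate to the chosen torus;
\item at $v$, its centralizer is $k_UR_vk_U^{-1}$ for some $k_U\in\pi(U)\cap H(F_v)$.
\end{itemize}
The centralizer $R$ of $t_U$ is generic, since no proper subgroup of $\fS_n$ meets every conjugacy class. The map $\pi$ is proper. By Lemma \ref{le:torus}, the element $k_Ua^\nu k_U^{-1}$ thus has a lift $b_U$ in the closure of $R(F)$ in $\widehat H_S$. This lift commutes with $t_U$.

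As $U$ shrinks, $t_U$ tends to $x$ and $\pi(b_U)$ tends to $a^\nu$. A limit point of the $b_U$ is then a lift of $a^\nu$ that commutes with $x$. The action on $\Hom_{\mathrm{cont}}(C_S,\Lambda)$ does not depend on the lift, and $x$ was arbitrary. So $a^\nu$ acts trivially. The kernel of the action of $H(F_v)$ is therefore a noncentral normal subgroup, hence is all of $H(F_v)$. This proves the claim.

Now let $\widehat H$ be the completion of $H(F)$ for the topology of arithmetic subgroups, and let $C_\emptyset$ be the kernel of $\widehat H\to H(\bA_F^\infty)$. Through the map $C_\emptyset\to C_S$, the homomorphism $f$ defines a character
\[
f_\emptyset\colon C_\emptyset\to\Lambda\subseteq\dR/\dZ,
\]
and we must show that $f_\emptyset=0$. By the claim, $f_\emptyset$ is invariant under conjugation. It thus defines a topological central extension of $H(\bA_F^\infty)$ by $\dR/\dZ$ that splits over $H(F)$.

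Every such extension is trivial by the main theorem of \cite{PR96}, because $H(F_\tau)=\SU(n-1,1)$ is not topologically simply connected. So $f_\emptyset$ extends to a continuous character of $\widehat H$. Finally, the dense subgroup $H(F)$ has no proper noncentral normal subgroup \cite[\S9.1]{PlR94}, hence is perfect. We conclude that $f_\emptyset=0$.
\end{proof}

\subsection{The injectivity theorem}\label{ss:injective}

Let $p$ and $\fp$ be as in Section \ref{ss:2}, and put
\[
\bH_p\coloneqq\varinjlim_{K^p}\rH^1(\Sh_{K_pK^p},\Lambda).
\]
The group $K_p\cap H(F\otimes\dQ_p)$ is topologically generated by pro-$p$ subgroups, so it has no nonzero continuous homomorphism to $\Lambda$. As in \eqref{eq:hs}, it follows that $\bH_p\to\bH$ is injective. We regard $\bH_p$ as a submodule of $\bH$.

For $c\in\bH_p$, define a locally constant function
\[
r_\fp(c)\colon\bar G(F)\backslash\bar G(\bA_F^\infty)\to\rH^1(C,\Lambda),\qquad g\mapsto\iota_g^*c.
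\]
The map $r_\fp$ is equivariant for $G(\bA_F^{\infty,p})$. If $u\in\bar H(F_\fp)$ stabilizes $C$, then
\begin{align}\label{eq:stabilizer}
r_\fp(c)(gu)=u^*\bigl(r_\fp(c)(g)\bigr).
\end{align}

\begin{lem}\label{le:equivariant}
Let $\cP$ be a torsor on $\Sh_K\otimes_EE^\ac$ whose class $c$ satisfies $r_\fp(c)=0$. Then the action of $K_\fp$ on the pullback of $\cP$ to $\varprojlim_{K'_\fp}\Sh_{K'_\fp K^\fp}$ extends to an action of $G(F_\fp)$ covering the Hecke action.
\end{lem}

\begin{proof}
It suffices to work over $\bC$. By (F1), we may assume that $\cP$ comes from $\cS_{K,W}$. By Lemma \ref{le:rz}, its pullback to each copy of $\cN$ in \eqref{eq:uniformization} is trivial. As $\cN$ is connected, the restriction of $\cP$ to the tube is pulled back from a $\bar G(F)$-equivariant torsor on the discrete set $\bar G(\bA_F^{\infty,\fp})/K^\fp$.

By (F2), the group $G(F_\fp)$ commutes with $\bar G(F)$ and does not move this factor. So over the tubes we obtain isomorphisms $g^*\cP\simeq\cP$ for $g\in G(F_\fp)$, each defined at a finite level. They satisfy the cocycle condition, and they are the tautological ones for $g\in K_\fp$. By Lemma \ref{le:tube}, they extend uniquely to the Shimura varieties, and the extensions have the same two properties.
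\end{proof}

\begin{theorem}\label{th:injective}
We have the following.
\begin{enumerate}
\item For every finite place $v$ of $F$, the only element of $\bH$ fixed by $H(F_v)$ is zero.
\item The map $r_\fp$ is injective on $\bH_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{le:equivariant}, the kernel of $r_\fp$ is fixed by $H(F_\fp)$. So (2) follows from (1).

For (1), let $c$ be fixed by $H(F_v)$, and represent it by a torsor $\cP$ of level $K$. Choose $S$ as in Subsection \ref{ss:characters} such that $K=K^S\times\prod_{\fp\in S}K_\fp$, and such that the residue characteristics in $S$ are good for $K$ and different from that of $v$.

Take $\fp\in S$. The function $r_\fp(c)$ is right invariant under the noncompact group $\bar H(F_v)$. By strong approximation, it is right invariant under $\bar H(\bA_F^\infty)$. By \eqref{eq:stabilizer}, its values are fixed by the group $U\subseteq\SU_3(\dF_p)$ of automorphisms $(x,y)\mapsto(x,y+b)$ of $C$ with $b^p+b=0$. This group has order $p$, and $C/U$ is a projective line. Hence $\rH^1(C,\Lambda)^U=0$, and $r_\fp(c)=0$ for every $\fp\in S$.

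Now pull $\cP$ back to the tower with level $K^S$ away from $S$ and infinite level at $S$, and restrict it to the neutral component. By Lemma \ref{le:equivariant}, each $H(F_\fp)$ with $\fp\in S$ acts on this torsor. The action commutes with the level subgroup at the other places of $S$. For distinct $\fp,\fp'\in S$, the commutator of the two actions is a bimultiplicative map $H(F_\fp)\times H(F_{\fp'})\to\Lambda$, which is trivial since the groups are perfect. So the restricted product of the $H(F_\fp)$ over $S$ acts on the torsor.

Put $\Gamma_S\coloneqq H(F)\cap K^S$. For $\gamma\in\Gamma_S$ and $z$ in the complex ball, we have $[\gamma z,1]=[z,\gamma_S^{-1}]$ in this tower. Thus, the pullback of $\cP$ to the ball carries an action of $\Gamma_S$ that extends the action of $H(F)\cap K$. In other words, the monodromy $H(F)\cap K\to\Lambda$ of $\cP$ extends to $\Gamma_S$.

By Proposition \ref{pr:character}, the class $c$ vanishes on the neutral component of $\Sh_\infty$. The same applies to every translate of $c$ under $G(\bA_F^\infty)$. Hence $c$ vanishes on every component, and $c=0$ by the compactness of $T$.
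\end{proof}

\section{Galois and Hecke actions}\label{ss:4}

In this section, we prove the results stated in the introduction. The two parts of Theorem \ref{th:main} are proved in Subsections \ref{ss:reciprocity} and \ref{ss:weil}, and the corollaries in Subsection \ref{ss:corollaries}.

\subsection{The reciprocity law}\label{ss:reciprocity}

\begin{proof}[Proof of Theorem \ref{th:main}(1)]
Fix $K$, and let $\rho$ be the representation of $\Gal(E^\ac/E)$ on the image of $\rH^1(\Sh_K,\Lambda)$ in $\bH$. This image is finite. So $\rho$ factors through $\Gal(E'/E)$ for some finite Galois extension $E'/F$ containing $E$ and the $N$-th roots of unity.

By Proposition \ref{pr:frobenius} and Theorem \ref{th:injective}(2), we have $\rho(\Fr_\fp)=-p$ for almost all inert primes $\fp$ of degree one. Take $s\in\Gal(E'/F)$ nontrivial on $E$. By the Chebotarev density theorem, it is a geometric Frobenius element over $F$ at a place above such a prime $\fp$. Then $s^2=\Fr_\fp$ and $\kappa(s)=-p$ in $\Lambda$. Therefore
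\begin{align}\label{eq:square}
\rho(s^2)=\kappa(s)\qquad\text{for every $s$ that is nontrivial on $E$}.
\end{align}
For $t\in\Gal(E'/E)$, apply \eqref{eq:square} to $s$ and to $ts$. Since $(ts)^2=t\cdot sts^{-1}\cdot s^2$, we obtain
\begin{align}\label{eq:conjugate}
\rho(t)\,\rho(sts^{-1})=\kappa(t).
\end{align}
It follows that $t\mapsto\rho(t)^{-1}=\kappa(t)^{-1}\rho(sts^{-1})$ is a homomorphism. Thus, the image of $\rho$ is abelian. Finally, we have $\Ver(s)=s^2$ and $\Ver(t)=t\cdot sts^{-1}$. So \eqref{eq:square} and \eqref{eq:conjugate} together say that $\rho\circ\Ver=\kappa$.
\end{proof}

\subsection{Integral Weil representations}\label{ss:weil}

Let $p$ and $\fp$ be as in Section \ref{ss:2}. Consider a tuple $y=(y_1,\dots,y_{n-2})$ of vectors in $V\cap L_p$ whose Gram matrix has the following properties:
\begin{itemize}
\item it is totally positive definite;
\item its determinant has valuation one at $\fp$, and is a unit at the other places above $p$.
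\end{itemize}
Put $V'\coloneqq y^\perp$ and $G'\coloneqq\UG(V')\subseteq G$. We have the tower of Shimura curves $\Sh'_\infty\to\Sh_\infty$ attached to $G'$. These curves are proper, since $V'$ is anisotropic at $\fp$.

\begin{proposition}\label{pr:curve}
Let $\ell\neq p$ be a prime, and let $c\in\bH_p$. If $gc$ restricts to zero on $\Sh'_\infty$ for every $g\in G(\bA_F^{\infty,\ell p})$, then $c=0$.
\end{proposition}

\begin{proof}
Let $\cZ_K\to\cS_{K,W}$ be the Kudla--Rapoport cycle attached to $y$; see \cite{KR14} and \cite[\S5.3]{Liu21}. It parameterizes tuples in $\Hom_{O_E}(A_0,A)\otimes\dZ_{(p)}$ that correspond to $y$ under the level structure away from $p$. It is finite and unramified over $\cS_{K,W}$. The tuples in $L_p$ with the Gram matrix of $y$ form a single $K_p$-orbit. Hence the generic fiber of $\cZ_K$ is the curve $\Sh'_{K'}$, where $K'\coloneqq K\cap G'(\bA_F^\infty)$.

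Along its supersingular locus, $\cZ_K$ is uniformized by the cycles $\cZ(x)\subseteq\cN$, where $x\in\bar V^{n-2}$ has the same Gram matrix as $y$. Such tuples $x$ exist by the Hasse principle. At $\fp$, the Gram matrix is equivalent to $\operatorname{diag}(1,\dots,1,p)$. By \cite{KR11}, the cycle $\cZ(x)$ is therefore the special divisor of a vector of norm $p$ in the Rapoport--Zink space of signature $(2,1)$. This divisor is flat over $W$ and contains a Fermat curve \cite{KR11}, and it is regular \cite{Ter13}.

Thus, $\cZ_K$ is regular and flat near its supersingular locus. Moreover, there is an element $g_0\in\bar G(\bA_F^\infty)$ such that $\iota_{g_0}$ factors through $\cZ_K$ for every $K^p$.

We claim that $\iota_{g_0}^*c=0$. The lattice $L'\coloneqq L_\fp\cap V'_\fp$ has Gram matrix $\operatorname{diag}(1,p)$, and $K'_\fp$ consists of the isometries that act trivially on $L'^\vee/L'$. So $K'_\fp\cap\SU(V'_\fp)$ is a pro-$p$ group. At the other places above $p$, the corresponding groups are copies of $\SL_2$ over the ring of integers. None of these groups has a nonzero continuous homomorphism to $\Lambda$. After shrinking $K^p$, we may therefore represent $c$ by a torsor $\cP$ on $\cS_{K,W}$ that is trivial on the geometric generic fiber of $\cZ_K$.

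Choose a vector $e\in V'$ as in Lemma \ref{le:cm}. By weak approximation for $G'$, every geometric component of $\Sh'_{K'}$ contains a point $[e,g']$ with $g'\in G'(\bA_F^{\infty,p})$. As in that lemma, this point of $\Sh'_{K'}$ is defined over $E_\fp$ and gives a $W$-point of $\cS_K$. The torsor $\cP$ is trivial at such a point. Hence $\cP$ is trivial on the generic fiber of $\cZ_K$ over $W[1/p]$ itself. By regularity and flatness, it is trivial on $\cZ_K$ near the supersingular locus. This proves the claim.

Applying the claim to $gc$, we see that $r_\fp(c)$ vanishes on $\bar G(F)\,g_0\,G(\bA_F^{\infty,\ell p})$. This set is dense in $\bar G(\bA_F^\infty)$ by weak approximation. So $r_\fp(c)=0$, and $c=0$ by Theorem \ref{th:injective}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(2)]
Let $\ell$, $q$ and $\varpi$ be the residue characteristic, the residue cardinality and a uniformizer at $w$. For a lattice $M=gL_w$ in $V_w$, put
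\[
x(M)\coloneqq\Fr_w^{-\val(\det g)}gc,
\]
which depends only on $M$. We have to show that $\CF_M\mapsto x(M)$ extends uniquely to a homomorphism.

If $M_2\subseteq M_1$ are lattices with $M_1/M_2\simeq(O_{E_w}/\varpi)^2$, then
\[
\CF_{M_1}+q\CF_{M_2}=\sum_{M_2\subsetneq M\subsetneq M_1}\CF_M .
\]
We first prove the corresponding relation
\begin{align}\label{eq:plane}
x(M_1)+q\,x(M_2)=\sum_{M_2\subsetneq M\subsetneq M_1}x(M).
\end{align}
The group $\GL(V_w)$ is transitive on such pairs, so it suffices to treat one pair.

Choose $\fp$ above a good prime $p\neq\ell$. By weak approximation, choose $y$ as above such that, in addition, it spans a self-dual sublattice of $L_\ell$. Then $L_w=L'_w\oplus L''_w$, where $L'_w\subseteq V'_w$ and $L''_w$ is spanned by $y$. Take $M_1\coloneqq L_w$ and $M_2\coloneqq\varpi L'_w\oplus L''_w$. The difference of the two sides of \eqref{eq:plane} is $\Fr_w^{-2}c'$, where
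\[
c'\coloneqq\bigl(\Fr_w^2-\tT'\Fr_w+q\langle\varpi\rangle'\bigr)c\in\bH_p .
\]
Here $\tT'$ and $\langle\varpi\rangle'$ are the Hecke operators of $\GL(V'_w)$ attached to $\operatorname{diag}(\varpi,1)$ and $\operatorname{diag}(\varpi,\varpi)$.

For $g\in G(\bA_F^{\infty,\ell p})$, the restriction of $gc$ to $\Sh'_\infty$ comes from a level that is hyperspecial at $\ell$. By the congruence relation \cite[Corollary~D.9]{Liu21}, the operator in parentheses kills the first $r$-adic cohomology of the curve at such a level, for every prime $r\neq\ell$. The cohomology of a proper smooth curve is torsion free, so the same holds with coefficients in $\Lambda$. Thus, $gc'$ restricts to zero on $\Sh'_\infty$. Proposition \ref{pr:curve} gives $c'=0$, which is \eqref{eq:plane}.

Now fix $a\geq 0$, and consider the lattices $M$ between $\varpi^aL_w$ and $\varpi^{-a}L_w$. Call $M$ \emph{cyclic} if $M/\varpi^aL_w$ is a cyclic module. The cyclic lattices correspond bijectively to the $O_{E_w}^\times$-orbits on $\varpi^{-a}L_w/\varpi^aL_w$. By triangularity, their characteristic functions form a basis of the invariant integer valued functions on this set. Define $\theta_c$ on this basis by $\theta_c(\CF_M)\coloneqq x(M)$.

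If $M_1$ is not cyclic, then there is a lattice $M_2$ as in \eqref{eq:plane} that contains $\varpi^aL_w$. By induction on the length of $M_1/\varpi^aL_w$, we get $\theta_c(\CF_{M_1})=x(M_1)$. So the maps for different $a$ are compatible, and they define the required homomorphism. It is unique because the functions $\CF_M$ span the source.
\end{proof}

\subsection{Proof of the corollaries}\label{ss:corollaries}

Keep the notation of Theorem \ref{th:main}(2). For $0\leq i\leq n$, let $\tT_{w,i}$ be the Hecke operator given by the lattices $M\subseteq L_w$ with $L_w/M\simeq(O_{E_w}/\varpi)^i$. Let $\langle\varpi\rangle=\tT_{w,n}$ be the central operator. By counting subspaces, the sum of $\CF_M$ over these lattices is $a_i\CF_{L_w}+b_i\CF_{\varpi L_w}$, where
\[
a_i\coloneqq\binom{n-1}{i}_q,\qquad b_i\coloneqq\binom{n}{i}_q-\binom{n-1}{i}_q .
\]
Applying $\theta_c$, we obtain
\begin{align}\label{eq:hecke}
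\tT_{w,i}\,c=\Fr_w^i\bigl(a_i+b_i\Fr_w^{-n}\langle\varpi\rangle\bigr)c .
\end{align}

\begin{proof}[Proof of Corollary \ref{co:subquotient}]
We may assume that $N$ is a power of a prime $r$. Let $I$ be the image of $\rH^1(\Sh_K,\Lambda)$ in $\bH$. Fix a conjugate symplectic character $\mu$ of weight one. Let $O$ be the ring of integers of a sufficiently large finite extension of $\dQ_r$, and regard $\mu^\alg$ as a Galois character with values in $O^\times$.

By Theorem \ref{th:main}(1), the Galois group acts on $I\otimes O\otimes(\mu^\alg)^{-1}$ through $T$. The center also acts through $T$. So this module is a quotient of a sum of copies of $O[\Delta]$, for some finite quotient $\Delta$ of $T\times T$.

For every character $(\psi,\chi)$ of $\Delta$, the character $\mu\psi$ is again conjugate symplectic of weight one. By \eqref{eq:liu}, there is a level $K'\subseteq K$ such that all the characters $(\mu^\alg\psi,\chi)$ occur in $\rH^1(A_{K'},\dQ_r^\ac)$. Hence $O[\Delta]\otimes\mu^\alg$ embeds in $\rH^1(A_{K'},\dZ_r)\otimes O$. This realizes $I$ as a subquotient of $\rH^1(A_{K'},\dZ_r)^{\oplus m}$ for some $m$, compatibly with the Galois group and the center.

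It remains to treat the Hecke operators. The groups of congruence classes of level $K'$ with coefficients in $\dZ/r^j$ have exponent bounded independently of $j$. So $\rH^1(A_{K'},\dZ_r)$ injects into $\varprojlim_j\rH^1(\Sh_\infty,\dZ/r^j)$. It follows that \eqref{eq:hecke} holds on $\rH^1(A_{K'},\dZ_r)$ as well as on $I$. Compatibility with the Hecke operators is then automatic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:finite}]
By the assumption on $N$, the field $E$ is linearly disjoint from $\dQ(\zeta_N)$. So there is an element $s\in\Gal(E^\ac/F)$ that is nontrivial on $E$ and fixes $\zeta_N$. By Theorem \ref{th:main}(1), $s^2$ acts on $\bH$ by $-1$, whereas it acts trivially on $T$. Since $N$ is odd, the last map in \eqref{eq:hs} is zero. We thus have an exact sequence
\[
0\to B_K\to\rH^1(\Sh_K,\Lambda)\to\bH^K\to 0.
\]

The group $T$ acts on $B_K=\rH^1(K,\sC^\infty(T,\Lambda))$ by translation, and on $\bH^K$ as the center. Both actions factor through a finite quotient $T_0$. By the Chebotarev density theorem, we may choose a place $w$ as in Theorem \ref{th:main}(2) such that $\Fr_w$ agrees with $s^2$ on $\bH^K$, on $\zeta_N$, and in $T_0$. Then $q\equiv 1\bmod N$, and we have $\Fr_w=-1$ and $\langle\varpi\rangle=1$ on $\bH^K$.

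Put $\Theta\coloneqq\sum_{i=0}^n\tT_{w,i}$. By \eqref{eq:hecke}, it acts on $\bH^K$ by
\[
\sum_{i=0}^n(-1)^i\binom{n-1}{i}+(-1)^n\sum_{i=0}^n(-1)^i\binom{n-1}{i-1}=0 .
\]
On the other hand, every class in $B_K$ is inflated from $K/\SL(L_w)$. So $\tT_{w,i}$ acts on $B_K$ by its degree times the translation by its determinant. The translation is trivial by the choice of $w$. Hence $\Theta$ acts on $B_K$ by $\sum_i\binom{n}{i}=2^n$.

It follows that $2^{-n}\Theta$ is a Galois equivariant projection of $\rH^1(\Sh_K,\Lambda)$ onto $B_K$, which gives the decomposition. The Galois group acts on $B_K$ through $T$, and on $\bH^K$ through an abelian quotient by Theorem \ref{th:main}(1). The corollary is proved.
\end{proof}

\end{document}
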